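\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{op}{Open Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}

\title{\MakeUppercase{Faster Range Counting Would Give\\ Better Locally Decodable Codes}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Biased range trees use near-linear space and answer planar dominance
counting queries as fast as the best comparison tree for a given query
distribution. We show that this cannot be done in three or more
dimensions, and that the $\log^{d-1}n$ query time of range trees cannot
be substantially improved, unless there are locally decodable codes far
better than any now known. The reduction applies to all cell-probe data
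structures. For example, near-linear space and $O(\log^\alpha n)$ expected
probes would give binary codes with
$F=\exp(O(\log^{\alpha/(d-1)}k\,\log\log k))$ probes and length $kF$ for
$k$-bit messages. For data structures that attach arbitrary words to boxes
of queries, we prove the corresponding lower bound unconditionally.
\end{abstract}

\section{Introduction}

Fix $d\ge2$, and let $S$ consist of $n$ points of $\R^d$. A
\emph{dominance counting query}, or $d$-sided counting query, is a point
$q$. Its answer is the number of points of $S$ that are at least $q$ in
every coordinate. When queries follow a known distribution $D$, a natural
benchmark is the least expected depth $\mu_D(T^*)$ of a comparison tree
that answers them. Such a tree may binary search every coordinate, so
$\mu_D(T^*)=O(\log n)$.

Dujmovi\'c, Howat and Morin \cite{dhm} matched this benchmark in the plane
using $O(n\log n)$ space, and asked whether near-linear space is enough in
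higher dimensions. A positive answer would give expected time $O(\log n)$
for every $D$. Their question therefore leads to a basic one about range
searching: must the query time grow by a logarithmic factor with each
dimension?

\subsection{Previous Work}

Afshani, Barbay and Chan \cite{abc} generalized the planar result of
\cite{dhm}. The odds-on trees of Bose et al.\ \cite{odds} make an
orthogonal search structure with $O(\log n)$ worst-case time
distribution-sensitive. For counting in dimension $d\ge3$, however, no such
structure of size $n\log^{O(1)}n$ is known. Range trees \cite{bentley} with
fan-out $b$ and fractional cascading use $n(b\log n)^{O(1)}$ space and, in
rank space, $O((\log n/\log b)^{d-1})$ probes. JaJa, Mortensen and Shi
\cite{jms} obtain time $O((\log n/\log\log n)^{d-1})$ with a smaller space
overhead.

Chazelle \cite{ch90} proved that this tradeoff is essentially optimal in
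the semigroup model, where stored values are sums of weights and can only
be added. In the cell-probe model, which allows any encoding,
P\u{a}tra\c{s}cu \cite{p07,p11} proved the bound
$\Omega(\log n/\log\log n)$ in the plane. Nothing superlogarithmic is known
there for any explicit static problem with polynomially many queries
\cite{larsen,garg}. Even for linear data structures, a sufficiently large
polylogarithmic bound would give new rigid matrices \cite{dgw}. This
explains why lower bounds are hard to prove, but it gives no evidence that
they are true.

Our evidence comes from locally decodable codes (LDCs) \cite{kt}. Two
problems about these codes have long been open. The first is whether a
constant number of probes is compatible with polynomial length; the best
constructions are superpolynomial \cite{yek,efr}. This is the coding form
of the question of private information retrieval with a constant number of
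servers and very little communication \cite{cgks}. The second is how few
probes suffice at near-linear length. To our knowledge, no construction for
$k$-bit messages has both its number of probes and its inverse rate below
$\exp(\log^{1/2-\eps}k)$; see \cite{kmrs}. Dvir \cite{dvir} used a
conjecture of this kind to obtain matrix rigidity. We know of no earlier
reduction from range counting to LDCs.

\subsection{New Results}

All our bounds concern the expected cost under a uniform query
distribution, so knowing $D$ in advance does not help.

Our main result (Theorem~\ref{thm:near}) turns any cell-probe structure
with $n\log^{O(1)}n$ space and cost $O(\log^\alpha n)$, $\alpha<d-1$, into
LDCs beyond the reach of known constructions. The structure may be adaptive
and nonlinear, and the points are unweighted. If $\alpha<(d-1)/2$, we get
progress on the second problem above. This includes any positive answer to
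the question of \cite{dhm} for $d\ge4$. More generally, if the number of
probes or the inverse rate of an LDC must be $\exp(\log^{\Omega(1)}k)$,
then dominance counting in near-linear space needs $\log^{\Omega(d)}n$
probes.

With space $n^{1+\eps}$, range trees make $O(\eps^{-(d-1)})$ probes. We
show that beating this by a large enough constant factor, for a single
$\eps$, gives constant-probe LDCs that tolerate polynomially more errors
than repetition does (Theorem~\ref{thm:const}). If the structure handles
weights and its probes do not depend on them, it gives constant-probe LDCs
of polynomial length, solving the first problem. So would an optimal
weighted biased range tree in $\R^3$ on a pointer machine. The same codes
follow from constant-time halfplane counting, or constant-time exact
distance oracles for sparse graphs, in space $n^{2-\eps}$.

These results are reductions. We do not prove an unconditional
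superlogarithmic cell-probe bound. We do prove the range-tree tradeoff
unconditionally for \emph{box-local} structures, in which each stored word
is read by a box of queries (Theorem~\ref{thm:box}). The words may encode
anything, so this bound does not follow from the semigroup bound. It
answers the question of \cite{dhm} negatively for this class in every
dimension $d\ge3$.

The idea is as follows. In the hard instance, each answer is the parity of
$m\approx\log^{d-1}n$ input bits, and one memory cell can be closely tied
to only a few of them. A query that makes far fewer than $m$ probes must
therefore recover most of its bits from cells that are not tied to them.
Each such bit can then be recovered in many different ways.

Section~\ref{sec:prelim} fixes the models. Section~\ref{sec:code} describes
the hard instance and builds a code from a data structure.
Section~\ref{sec:bounds} proves the theorems, and Section~\ref{sec:summary}
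discusses what remains.

\section{Preliminaries}\label{sec:prelim}

Logarithms are binary, and hidden constants may depend on $d$.

\paragraph{Data Structures.}
A \emph{cell-probe structure} stores its input in $s$ cells of $w$ bits.
A deterministic query algorithm reads cells adaptively, and its cost is the
number of cells read. Our inputs have integer coordinates of absolute value
at most $n$. The \emph{uniform distribution} is the one on the grid $X$ of
Section~\ref{sec:instance}.

In the weighted problem, a query asks for the total weight of the points
that dominate it. A weighted structure is \emph{oblivious} if the addresses
it reads do not depend on the weights. It is \emph{linear} if, in addition,
each cell is an integer combination of weights and each answer is an
integer combination of the cells read, with coefficients independent of the
weights. Structures in the semigroup and group models are linear.

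\paragraph{Codes.}
An \emph{LDC} with \emph{tolerance} $\delta$ encodes each $x\in\{0,1\}^k$
as a word of $L$ symbols. Given an index $i$ and a word that differs from
the encoding of $x$ in at most $\delta L$ positions, a randomized, possibly
adaptive, decoder probes a few symbols and returns $x_i$ with probability
at least $2/3$. Repeating every bit gives tolerance $\Theta(1/k)$. Padding
messages with zeros lets us restrict attention to convenient values of $k$.

It helps to let the encoder and decoder share \emph{public coins} $R$. The
\emph{$\delta$-damage} of $(R,x,i)$ is the largest probability, over the
decoder's private coins, with which $\delta L$ errors can make it fail. The
errors may depend on $R$. The next lemma adapts Newman's argument
\cite{newman}.

\begin{lem}\label{lem:coins}
Suppose a code with public coins has length $L$, $w$-bit symbols and $p$
probes, and that its expected $\delta$-damage is at most $1/4$ for all $x$
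and $i$. Let $\kappa=\lceil\log(k+1)/w\rceil$. Then there is an LDC with
$w$-bit symbols, $p+\kappa$ probes, length between $L$ and
$O(\kappa L\log k)$, and tolerance $\delta/(200\kappa)$.
\end{lem}

\begin{proof}
Say that a list of $M$ values of $R$ \emph{suits} $x$ if, for every $i$,
its average damage is at most $0.26$. By Hoeffding's inequality, for some
$M=O(\log k)$ a random list suits any fixed $x$ with probability at least
$1/2$. Hence there are $k+1$ lists such that every $x$ is suited by one of
them.

Encode $x$ by the $M$ codewords of a list that suits it, followed by $ML$
copies of the number of that list, each taking $\kappa$ symbols. The
decoder reads a random copy of the number and then decodes from a random
one of the $M$ codewords. There are at most $\delta ML/100$ errors. So at
most $1\%$ of the copies are hit, and at most $1\%$ of the codewords have
more than $\delta L$ errors. The failure probability is at most $0.28$.
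\end{proof}

\paragraph{Spread Codes.}
Consider a code with public coins. Suppose that, for each $(R,x,i)$, some
runs of the decoder on the uncorrupted codeword are designated \emph{good},
and that good runs return $x_i$. Let $\nu(y)$ be the probability, over the
private coins, that the run is good and reads position $y$. The code is
\emph{spread with load $\Lambda$} if, for all $x$ and $i$,
\[
  \Pr(\text{the run is not good})\le 1/25
  \qquad\text{and}\qquad
  \E_R\|\nu\|_2^2\le\Lambda/L .
\]
The first probability is over both kinds of coins. Errors can affect a good
run only if it reads one of them. By Cauchy--Schwarz, a set of $\delta L$
positions has $\nu$-mass at most $\sqrt{\delta L}\,\|\nu\|_2$. So the
expected $\delta$-damage is at most $1/25+\sqrt{\delta\Lambda}$. When
symbols have at least $\log(k+1)$ bits, Lemma~\ref{lem:coins} therefore
gives
\begin{equation}\label{eq:spread}
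  \text{an LDC with one more probe, length $O(L\log k)$, and tolerance
  $\Omega(1/\Lambda)$.}
\end{equation}

\paragraph{Parity Problems.}
A \emph{parity problem} consists of a finite set $X$ of queries and maps
$\pi_1,\dots,\pi_m:X\to\Z_k$, each having $k$ fibres of equal size. Its
input is an array $z\in\{0,1\}^{m\times k}$, and the answer to $q$ is
\[
  f_z(q)=z_{1,\pi_1(q)}\oplus\cdots\oplus z_{m,\pi_m(q)} .
\]
Probabilities on $X$ are uniform. A structure \emph{solves} the problem
with parameters $(s,w,t)$ if it has $s$ cells of $w$ bits, always reads at
most $t$ cells, none of them twice, and is correct with probability at
least $0.99$ for uniform $z$ and $q$. A correct structure of expected cost
$\tau$ meets this definition once we abort it after
$t=\lfloor100\tau\rfloor$ probes. If the structure is oblivious, the
aborted queries do not depend on $z$.

\section{From Data Structures to Codes}\label{sec:code}

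We first isolate the property that makes a parity problem hard, then verify
it for dominance counting, and then construct the code.

\subsection{Diffuse Problems}

Fix $a\ge1$. For $Q\subseteq X$ and $q\in Q$, say that $Q$ \emph{exposes}
the pair $(j,q)$ if the fibre of $\pi_j$ through $q$ contains more than
$|Q|/a$ elements of $Q$. A parity problem is \emph{$(a,s,t)$-diffuse} if
every $Q$ with $\Pr(Q)\ge1/(100s)$ exposes at most $m|Q|/(100t)$ pairs.

\begin{lem}\label{lem:diffuse}
Suppose that some pairs of distinct indices are declared \emph{distant},
that every set of more than $r$ indices contains a distant pair, and that
fibres of distant maps intersect in probability at most $\theta$. If
\[
  100\,s\,a^2m^3\theta\le1\qquad\text{and}\qquad 100\,t(r+1)\le m,
\]
then the problem is $(a,s,t)$-diffuse.
\end{lem}

\begin{proof}
Let $\Pr(Q)\ge1/(100s)$. Each map has fewer than $a$ fibres that contain
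more than $|Q|/a$ elements of $Q$. The queries that lie in two such fibres,
belonging to distant maps, have total probability at most
$a^2m^2\theta\le\Pr(Q)/m$. These queries account for at most $|Q|$ exposed
pairs. Every other query accounts for at most $r$. The total is at most
$(r+1)|Q|\le m|Q|/(100t)$.
\end{proof}

\subsection{The Hard Instance}\label{sec:instance}

We use the dyadic boxes familiar from pointer-machine lower bounds
\cite{aal}. Let $k=2^h$ and $X=\{0,\dots,2^h-1\}^d$. A \emph{shape} is a
vector $\ell$ of $d$ nonnegative integers with sum $h$. The number of
shapes is
\[
  m=\binom{h+d-1}{d-1}\ge\frac{h^{d-1}}{(d-1)!}.
\]
Let $\pi_\ell(q)$ be the concatenation, over $i$, of the first $\ell_i$
bits of $q_i$. The fibres of $\pi_\ell$ are $k$ congruent boxes. We call
this parity problem the \emph{dyadic problem}.

The indicator of a box $\prod_i\{a_i,\dots,b_i\}$ at $q$ is
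$\prod_i([q_i\le b_i]-[q_i\le a_i-1])$. Modulo $2$, this is the number of
\emph{corners}, that is, points of $\prod_i\{a_i-1,b_i\}$, that dominate
$q$. Weight each corner by the number of fibres that have it as a corner
and whose bit in $z$ is $1$. Then $f_z(q)$ is the parity of a weighted
dominance query on a fixed set of at most $n=2^dmk$ points. It is also the
parity of the unweighted query on the points of odd weight. In both cases
we pad to exactly $n$ points with points that dominate no query. Thus a
structure for dominance counting, weighted or not, solves the dyadic
problem. Note that $n=kh^{O(1)}$.

\begin{lem}\label{lem:dyadic}
Let $s\ge k$ and $\Delta=\lceil\log(100a^2m^3s/k)\rceil$. If
$t\le c_d(h/\Delta)^{d-1}$, where $c_d=1/(200(d-1)!)$, then the dyadic
problem is $(a,s,t)$-diffuse.
\end{lem}

\begin{proof}
Call two shapes distant if they differ by at least $\Delta$ in some
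coordinate. For distant shapes, $\sum_i\max(\ell_i,\ell'_i)\ge h+\Delta$,
so their fibres intersect in probability at most $\theta=2^{-\Delta}/k$. In
a set of shapes with no distant pair, each coordinate takes at most
$\Delta$ values, and $d-1$ coordinates determine the last. Apply
Lemma~\ref{lem:diffuse} with $r=\Delta^{d-1}$.
\end{proof}

\subsection{The Clean Queries}

Suppose an $(a,s,t)$-diffuse problem is solved with parameters $(s,w,t)$.
For a fixed input $z$, let $Q_c$ be the set of queries that read cell $c$,
and let $\mu_c=\Pr(Q_c)$. Then $\sum_c\mu_c\le t$. Call $(z,j,q)$
\emph{clean} if $q$ is answered correctly and, for every cell $c$ that it
reads, $\mu_c\ge1/(100s)$ and $Q_c$ does not expose $(j,q)$.

\begin{lem}\label{lem:clean}
A uniformly random triple is clean with probability at least $0.97$.
Moreover, for all $z$, $j$, $c$ and $v\in\Z_k$,
\begin{equation}\label{eq:clean}
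  \Pr_q\bigl((z,j,q)\text{ is clean and }q\in Q_c\bigm|\pi_j(q)=v\bigr)
  \le k\mu_c/a .
\end{equation}
\end{lem}

\begin{proof}
The answer is wrong with probability at most $0.01$. Cells with
$\mu_c<1/(100s)$ are read with total probability at most $0.01$. By
diffuseness, the remaining cells expose $(j,q)$ with total probability at
most $\sum_c\mu_c/(100t)\le0.01$.

If the event in (\ref{eq:clean}) is nonempty, the fibre contains at most
$|Q_c|/a$ elements of $Q_c$. The fibre has size $|X|/k$, which gives the
bound.
\end{proof}

\subsection{The Code}

Popular cells must be replicated, as in the smoothing of codes \cite{kt}
and in low-contention dictionaries \cite{aey}. For an adaptive structure,
however, popularity depends on the input, which the decoder does not know.
We handle this with a sequence of hash tables.

\begin{lem}\label{lem:main}
Suppose an $(a,s,t)$-diffuse problem, with $a\le k\le s$, is solved with
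parameters $(s,w,t)$. Let $B\ge2$ be an integer and let
$U=\lceil\log_B(100s)\rceil$. Then there is a spread code for $k$-bit
messages with $tU$ probes and symbols of $w+\lceil\log s\rceil+1$ bits,
whose length and load are
\[
  L=100Ut^2B^U\le10^4\,Ut^2Bs
  \qquad\text{and}\qquad
  \Lambda=200\,U^2t^3Bk/a .
\]
\end{lem}

\begin{proof}
The public coins are an index $j$, a shift $\sigma\in\Z_k$, a mask
$\rho\in\{0,1\}^{m\times k}$, and functions $g_1,\dots,g_U$, where $g_u$
maps cell addresses to $T_u=100t^2B^u$ slots. All are uniform and
independent.

\emph{Encoding.}
Obtain $z$ from $\rho$ by adding $x_i$, modulo $2$, to entry
$(j,i+\sigma)$ for each $i\in\Z_k$. Build the data structure for $z$. For
$1\le u\le U$, let $H_u=\{c:\mu_c\ge B^{-u}\}$, so that $|H_u|\le tB^u$.
Table $u$ has $T_u$ slots. A slot holds the address and contents of one
cell of $H_u$ that $g_u$ maps to it, and is blank if there is none. The
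codeword consists of $B^{U-u}$ copies of table $u$, for each $u$. Its
length is $L$.

\emph{Decoding.}
To find $x_i$, choose $q$ uniformly subject to $\pi_j(q)=i+\sigma$, and
simulate the query algorithm on $q$. To read cell $c$, try
$u=1,2,\dots,U$ in turn, probing slot $g_u(c)$ in a random copy of table
$u$, until a slot shows address $c$. Give up if none does. Return the
answer plus $f_\rho(q)$, modulo $2$.

\emph{Good runs.}
Let $u(c)$ be the least $u$ with $c\in H_u$. If $(z,j,q)$ is clean, then
$u(c)$ exists for each cell that $q$ reads. A run is good if $(z,j,q)$ is
clean and no such cell $c$ shares its slot in table $u(c)$ with another
member of $H_{u(c)}$. A good run simulates the query faithfully and returns
$f_z(q)\oplus f_\rho(q)=x_i$.

For fixed $x$ and $i$, the mask and shift make $(z,j,q)$ uniformly
distributed. Each of the at most $t$ cells read suffers a collision with
probability at most $tB^u/T_u=1/(100t)$. By Lemma~\ref{lem:clean}, a run
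fails to be good with probability at most $0.04$.

\emph{Load.}
Fix $j$, $\sigma$, $\rho$ and a table $u$. A good run looks for $c$ in
table $u$ only if $u\le u(c)$, and in that case $\mu_c\le B^{1-u}$. For
these cells let $\phi(c)$ be the left side of (\ref{eq:clean}) with
$v=i+\sigma$, and let $\phi(c)=0$ for all others. Then $\phi$ does not
depend on $g_u$, and
\[
  \sum_c\phi(c)\le t,\qquad \max_c\phi(c)\le kB^{1-u}/a .
\]
A copy $y$ of a slot has $\nu(y)\le B^{u-U}\sum\phi(c)$, where the sum is
over the cells that $g_u$ maps to this slot. Summing over all copies of
table $u$,
\[
  \E_{g_u}\sum_y\nu(y)^2
  \le B^{u-U}\Bigl(\sum_c\phi(c)^2+\frac{t^2}{T_u}\Bigr)
  \le B^{u-U}\Bigl(\frac{tkB^{1-u}}{a}+\frac{B^{-u}}{100}\Bigr)
  \le\frac{2tkB^{1-U}}{a}.
\]
Adding this over the $U$ tables gives $\E\|\nu\|_2^2\le\Lambda/L$.
\end{proof}

\section{Optimality of Range Trees}\label{sec:bounds}

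The code of Lemma~\ref{lem:main} improves on repetition by a factor of
about $a/B$. We now apply it repeatedly to raise its tolerance to a
constant.

\subsection{Near-Linear Space}

The following concatenation step is in the spirit of the distance
amplification in \cite{kmrs,cy}. Let $\Phi(h)$ be the least integer $F$ for
which there is a binary LDC for $2^h$ bits with at most $F$ probes, length
at most $F2^h$, and tolerance $1/F$. The Hadamard code shows that $\Phi(h)$
is finite.

\begin{lem}\label{lem:concat}
Suppose there is a spread code for $2^h$ bits with length $L$, $w$-bit
symbols, $p$ probes and load $\Lambda$, where $1\le\Lambda\le L$. Let
$h'=\lceil\log(w\lceil\Lambda\rceil)\rceil$. Then
\[
  \Phi(h)\le\bigl(2hpw\lceil L/2^h\rceil\bigr)^{O(1)}\,\Phi(h') .
\]
\end{lem}

\begin{proof}
Let $b=\lceil\Lambda\rceil$ and $Z=\lceil L/b\rceil\le2L/b$. Pad the
codeword to $Zb$ symbols, and use public coins to divide its positions
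uniformly at random into $Z$ blocks of size $b$. Encode the $bw$ bits of
each block with the code that attains $F=\Phi(h')$. The total length is at
most $ZF2^{h'}\le4LwF$.

The decoder simulates that of the spread code. It recovers each bit that it
needs by taking the majority of $O(\log(2pw))$ runs of the inner decoder.
For a block whose fraction of errors is at most $1/F$, this makes the
failure probability at most $1/(100pw)$.

Let $\hat\nu$ assign to each block the sum of $\nu$ over its positions. Two
distinct positions share a block with probability at most $1/Z$, and
$\|\nu\|_1\le p$. Hence
\[
  \E\|\hat\nu\|_2^2\le\Lambda/L+p^2/Z\le3p^2/Z .
\]
Put $\delta=1/(300p^2F)$. If the overall fraction of errors is at most
$\delta$, then at most $Z/(300p^2)$ blocks have a fraction above $1/F$.
Their $\hat\nu$-mass is at most $\sqrt{Z/(300p^2)}\,\|\hat\nu\|_2$, whose
expectation is at most $0.1$. The expected $\delta$-damage is therefore at
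most $0.04+0.1+0.01$. Finish by applying Lemma~\ref{lem:coins} to this
binary code.
\end{proof}

\begin{thm}\label{thm:near}
Let $0<\alpha<d-1$ and $\beta=\alpha/(d-1)$. Suppose that dominance
counting in $\R^d$ has a cell-probe structure with $n\log^{O(1)}n$ cells of
$\log^{O(1)}n$ bits and expected cost $O(\log^\alpha n)$ under the uniform
distribution. Then the following exist for all large $k$.
\begin{enumerate}
\item[(a)] An LDC for $k$ bits with $\log^{O(1)}k$ probes, symbols of
$\log^{O(1)}k$ bits, and length $k\log^{O(1)}k$, that corrects
$\exp(\Omega(\log^{1-\beta}k))$ errors.
\item[(b)] A binary LDC for $k$ bits with tolerance $1/100$, $F$ probes and
length at most $kF$, where $F=\exp(O(\log^\beta k\,\log\log k))$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $k=2^h$ with $h$ large. The dyadic problem is solved with
$k\le s\le kh^{O(1)}$, $w=h^{O(1)}$ and $t=O(h^\alpha)$. Set
$a=2^{2ch^{1-\beta}}$ for a small constant $c>0$. In Lemma~\ref{lem:dyadic}
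we have $\Delta\le5ch^{1-\beta}$, so
\[
  c_d(h/\Delta)^{d-1}\ge c_d(5c)^{1-d}h^\alpha\ge t
\]
when $c$ is small enough. The problem is thus $(a,s,t)$-diffuse.
Lemma~\ref{lem:main} with $B=2$ gives a spread code with $h^{O(1)}$ probes,
symbols of $h^{O(1)}$ bits, $k\le L\le kh^{O(1)}$, and
$\Lambda=h^{O(1)}k/a$. Part (a) follows from (\ref{eq:spread}).

Lemma~\ref{lem:concat} gives $\Phi(h)\le h^{O(1)}\Phi(h')$ for some
$h'\le h-ch^{1-\beta}$. By concavity, $(h')^\beta\le h^\beta-c\beta$. After
$O(h^\beta)$ such steps the argument is bounded by a constant. Hence
$\Phi(h)\le h^{O(h^\beta)}$.

It remains to raise the tolerance $\delta=1/\Phi(h)$ to a constant, which
we do with the expander construction of Alon et al.\ \cite{abnnr}. Let $N$
be the length of the code. Take an $r$-regular bipartite multigraph on
$N+N$ vertices whose normalized second singular value is at most
$\sqrt\delta$, with $r=\delta^{-O(1)}$. A power of a constant-degree
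expander will do. Put the codeword on the left vertices. Each right vertex
stores the $r$ bits at the other ends of its edges, in a binary code of
length $O(r)$ that corrects a $1/10$ fraction of errors.

If $1/100$ of all bits are corrupted, then at most $N/10$ right vertices
decode wrongly. By the singular value bound, at most
$\delta(N/10)/0.4^2\le\delta N$ left vertices have half or more of their
edges going to these. Taking the majority at each left vertex therefore
gives access to a word with at most $\delta N$ errors, at $O(r^2)$ probes
per bit. This proves (b).
\end{proof}

For comparison with part (a), Reed--Muller codes applied to short blocks
correct only $\exp(O((\log\log k)^2))$ errors with these parameters, and we
know of nothing better.

\subsection{A Constant Number of Probes}

Here the amplification must finish in a constant number of rounds. A
\emph{smooth code with load $\Lambda$} has, for each $i$, a distribution
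over sets of at most $p$ positions. Each of these sets determines $x_i$ for
every $x$, and each position is included with probability at most
$\Lambda/L$. The next lemma shows that, for smooth codes, any polynomial
improvement on repetition already gives constant tolerance.

\begin{lem}\label{lem:boost}
Let $p$ and $\gamma>0$ be constants. Suppose that for all large $k$ there
is a smooth code with $p$ probes, length $k^{O(1)}$, symbols of
$\log^{O(1)}k$ bits, and load $k^{1-\gamma}$. Then there are LDCs with
$O(1)$ probes, length $k^{O(1)}$, symbols of $\log^{O(1)}k$ bits, and
constant tolerance. If the given codes are binary and linear, so are these.
\end{lem}

\begin{proof}
We first balance the given code for $K$-bit messages. By repeating the
whole codeword we may assume $L\ge K$. Let $\psi_v(y)$ be the probability
of reading $y$ when decoding bit $v$, and let $\bar\psi$ be the average of
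the $\psi_v$. Replace position $y$ by
$\max(1,\lceil\bar\psi(y)L/p\rceil)$ copies, and read a random copy. The
new length $L'$ is at most $2L$. In the new code, $\bar\psi\le2p/L'$ and
$\psi_v\le2K^{1-\gamma}/L'$ at every position, so
\[
  \|\bar\psi\|_2^2\le2p^2/L',\qquad
  \|\psi_v\|_2^2\le2pK^{1-\gamma}/L' .
\]

We now build codes $C_0,C_1,\dots$ for $k$ bits, starting with the
identity. The code $C_u$ has $p^u$ probes and length $L_u\ge k$. With
$\nu_i$ its vector of reading probabilities for bit $i$, put
$\Lambda_u=(L_u/k)\sum_i\|\nu_i\|_2^2$. Thus $\Lambda_0=k$.

To obtain $C_{u+1}$, permute the positions of $C_u$ by a permutation
$\sigma$. For each bit position within a symbol, apply the balanced code
with $K=L_u$ to the resulting string of $L_u$ bits. Combine corresponding
symbols of these codewords into one symbol. A single run of the balanced
decoder recovers a whole symbol of $C_u$. The new reading probabilities are
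at most $\sum_y\nu_i(y)\psi_{\sigma(y)}$.

For random $\sigma$ and $y\ne y'$, we have
$\E\langle\psi_{\sigma(y)},\psi_{\sigma(y')}\rangle
\le\frac{K}{K-1}\|\bar\psi\|_2^2\le4p^2/L'$. Expanding the square and using
$\|\nu_i\|_1\le p^u$, we find a $\sigma$ for which
\[
  \Lambda_{u+1}\le2p\,k^{-\gamma}\Lambda_u+4p^{2u+2}.
\]
For $u=\lceil1/\gamma\rceil$ this gives $\Lambda_u=O(1)$. The length is
still polynomial and the symbol size is still polylogarithmic.

At least half of the indices satisfy $\|\nu_i\|_2^2\le2\Lambda_u/L_u$. Fix
the other message bits to zero. By Cauchy--Schwarz, the remaining bits can
be decoded with tolerance $1/(18\Lambda_u)$. Every step preserves binary
linear codes.
\end{proof}

\begin{thm}\label{thm:const}
There is a constant $c>0$, depending only on $d$, with the following
property. Suppose that, for some fixed $\eps\in(0,1]$, dominance counting
in $\R^d$ has a cell-probe structure with $n^{1+\eps}$ cells of
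$\log^{O(1)}n$ bits and expected cost at most $c\,\eps^{-(d-1)}$ under the
uniform distribution. Then there are LDCs for $k$ bits with $O(1)$ probes,
length $k^{O(1)}$, symbols of $\log^{O(1)}k$ bits, and
\begin{enumerate}
\item[(a)] tolerance $k^{-1+\Omega(1)}$;
\item[(b)] constant tolerance, if the structure is oblivious.
\end{enumerate}
If the structure is linear, the codes in (b) are binary and linear.
\end{thm}

\begin{proof}
Take $a=k^\eps$ in Lemma~\ref{lem:dyadic}. Then
$\Delta=3\eps h+O(\log h)\le4\eps h$ for large $h$. With
$c=c_d4^{1-d}/100$, the dyadic problem is $(a,s,t)$-diffuse for the
constant $t=\lfloor100c\,\eps^{-(d-1)}\rfloor$. From here on we use only
that $t=O(1)$, $k\le s\le k^{O(1)}$, and $a=k^\gamma$ for a constant
$\gamma\in(0,1]$.

For (a), apply Lemma~\ref{lem:main} with $B=\lceil k^{\gamma/2}\rceil$.
Then $U=O(1)$ and $\Lambda=O(k^{1-\gamma/2})$, and (\ref{eq:spread}) gives
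the code.

For (b), the sets $Q_c$ do not depend on $z$. Counting all aborted queries
as incorrect, cleanness does not depend on $z$ either. Fix $j$ so that
$97\%$ of the queries are clean. At least $k/2$ fibres of $\pi_j$ are at
least half clean. Put the message in the corresponding entries of $z$, and
put zeros everywhere else. Store $\lceil\mu_cs\rceil$ copies of each cell
$c$, for a total length of at most $(t+1)s$.

To decode a bit, run a random clean query from its fibre, reading random
copies. By (\ref{eq:clean}), each copy is read with probability at most
$2k/(as)$. This is a smooth code with load $2(t+1)k/a=O(k^{1-\gamma})$, and
Lemma~\ref{lem:boost} applies. For a linear structure, reduce all cells
modulo $2$ first.
\end{proof}

\begin{cor}\label{cor:pointer}
Let $d\ge3$. Suppose that a pointer-machine structure for weighted
dominance counting has $n^{1+o(1)}$ nodes of $\log^{O(1)}n$ bits, that its
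pointers and search paths do not depend on the weights, and that its
expected time is $O(\mu_D(T^*)+1)$ for all $S$ and $D$. Then the codes of
Theorem~\ref{thm:const}(b) exist.
\end{cor}

\begin{proof}
We may assume that each node has two pointers. A query explores a binary
tree of some size $T$, where $\E T=O(\log n)$. Let
$r=\lfloor(\eps/8)\log n\rfloor$. Repeatedly cutting off a lowest subtree
with at least $r$ nodes divides this tree into at most $1+T/r$ connected
pieces, each with fewer than $2r$ nodes.

A piece is specified by its top node and $4r$ bits. Store the contents of
every possible piece in its own cell. This is an oblivious structure with
at most $n^{1+\eps}$ cells and expected cost $O(1/\eps)$, where the
constant does not depend on $\eps$. For small $\eps$ this is below
$c\,\eps^{-(d-1)}$.
\end{proof}

The reduction is not specific to orthogonal ranges.

\begin{cor}\label{cor:other}
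Let $\eps\in(0,1)$. The codes of Theorem~\ref{thm:const}(a) exist if either
of the following problems has a structure with $O(n^{2-\eps})$ cells of
$\log^{O(1)}n$ bits and $O(1)$ probes per query: halfplane range counting
on $n$ points, or exact distance queries in an undirected graph with $n$
edges and polynomially bounded integer lengths. If the structure is
oblivious to the point weights or edge lengths, the codes of
Theorem~\ref{thm:const}(b) exist.
\end{cor}

\begin{proof}
Let $t$ be twice the number of probes, $m=200t$, $e$ a positive integer
constant, and $b>m$ a prime. Put $k=b^e$, and let $X$ consist of the pairs
$(u,v)$ of vectors in $\{0,\dots,b-1\}^e$. For $1\le j\le m$, let
$\pi_j(u,v)=(u+jv)\bmod b$, numbering the $k$ possible values arbitrarily.
Fibres of distinct maps share exactly one query. If $s\le k^{2-\eps/2}$,
then Lemma~\ref{lem:diffuse}, with $r=1$ and $\theta=k^{-2}$, shows that
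the problem is $(k^{\eps/5},s,t)$-diffuse for large $b$. By the proof of
Theorem~\ref{thm:const}, it suffices to solve this problem with that many
cells.

For halfplanes, take $e=1$. Include the point $(j,y)$, for $1\le j\le m$
and $0\le y<(m+1)b$, exactly when $z_{j,\,y\bmod b}=1$, or give it that
weight. There are $O(k)$ points. The answer $f_z(u,v)$ is the parity of the
count on the line $y=u+vx$, which is a difference of two halfplane counts.

For distances, take $e>4/\eps$, and let layers $0,\dots,me$ be copies of
$\{0,\dots,(m+1)b\}^e$. An edge from layer $i$ to layer $i+1$ adds some
$g\in\{0,\dots,b-1\}$ to coordinate $1+(i\bmod e)$ and has length
$W+(m+1)g^2$. If it enters vertex $y$ of layer $je$, add $z_{j,\,y\bmod b}$
to its length. For a large enough $W=b^{O(1)}$, a shortest path from $u$ in
the first layer to $u+mv$ in the last never moves back a layer. By strict
convexity of $g^2$, it adds exactly $v$ in each round of $e$ steps. Its
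length is a known quantity plus $\sum_jz_{j,\pi_j(u,v)}$. The graph has
$O(b^{e+1})$ edges, so $s\le k^{2-\eps/2}$ for large $b$.
\end{proof}

\subsection{Box-Local Structures}

A \emph{box-local} structure stores at most $s$ \emph{records}, each
consisting of an axis-parallel box and a $w$-bit word. Both may depend on
the input in any way. The answer to $q$ must be a fixed function of $q$ and
the records whose boxes contain $q$. The cost of $q$ is the number of these
records, and finding them is free.

This model covers any structure in which each cell is read by a union of a
constant number of boxes of queries. Examples are $k$-d trees and range
trees, with or without fractional cascading. Here no hypothesis about codes
is needed.

\begin{thm}\label{thm:box}
Every box-local structure for unweighted dominance counting in $\R^d$ with
$s\ge n$ records has an input on which its expected cost under the uniform
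distribution is
\[
  \Omega\left(\Bigl(\frac{\log n}{\log((s/n)\,w\log n)}\Bigr)^{d-1}\right).
\]
\end{thm}

\begin{proof}
Use the dyadic problem, with the largest $h$ for which $2^dmk\le n$, and
clip all boxes to $X$. Choose $z$, a shape $\ell$, and $q$ uniformly, and
let $t$ be the expected cost. Since $f_z(q)$ is a uniform bit for each $q$,
we have $t\ge1/2$. Put
\[
  \Delta=\lceil\log(1000\,m(w+2dh)s/k)\rceil ,
\]
and suppose that $t\le c(h/\Delta)^{d-1}$ for a small constant $c>0$. Then
$t\le m$ and $h\ge d\Delta$. We derive a contradiction.

Let $G$ be the set of queries obtained from $q$ by changing only bits
$\ell_i-\Delta+1,\dots,\ell_i$ of coordinate $i$, for those $i$ with
$\ell_i\ge\Delta$. For fixed $\ell$, these sets partition $X$ into parts of
a common size $g\ge2^\Delta$. The members of $G$ lie in distinct fibres of
$\pi_\ell$, so their answers are independent uniform bits.

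We claim that, with probability at least $0.98$, every stored box that
contains $q$ contains at least $2^\Delta$ members of $G$. Write the side
lengths of a box, counted in grid values, as $2^{h-v_i}$ with real
$v_i\ge0$. There are three kinds of boxes.
\begin{enumerate}
\item Boxes with $\sum_iv_i>h+\Delta$. The probability that $q$ lies in one
is at most $s2^{-\Delta}/k\le0.001$.

\item Other boxes with $v_i>\ell_i-2\Delta$ for all $i$. Because
$\sum_i\ell_i=h$, such a box has
$v_i-(2d-1)\Delta<\ell_i<v_i+2\Delta$ for all $i$. So a given box is of
this kind for at most $((2d+1)\Delta)^{d-1}$ shapes. The probability that
$q$ lies in one is at most $t((2d+1)\Delta)^{d-1}/m\le0.01$.

\item The remaining boxes, which have $v_i\le\ell_i-2\Delta$ for some $i$.
For all but a $2\cdot2^{-\Delta}$ fraction of the points $q$ of such a box,
its $i$th side contains the whole aligned interval of length
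$2^{h-\ell_i+\Delta}$ around $q_i$. The box then contains the $2^\Delta$
members of $G$ that differ from $q$ only in coordinate $i$. The exceptions
have total probability at most $2t2^{-\Delta}\le0.002$.
\end{enumerate}
This proves the claim.

Let $\mathcal L$ be the list of records whose boxes contain at least
$2^\Delta$ members of $G$. Then $2^\Delta|\mathcal L|$ is at most the total
cost of the queries in $G$, so $\E(|\mathcal L|/g)\le t2^{-\Delta}$. The
list has a prefix-free encoding with $(w+2dh+1)|\mathcal L|+1$ bits. Given
$\ell$ and $G$, answer every query in $G$ using only the records in
$\mathcal L$. By the claim, the expected fraction of wrong answers is at
most $0.02$.

Apply Fano's inequality to each of the $g$ independent answer bits, divide
by $g$, and average over $\ell$ and $G$. With $\mathrm H$ the binary
entropy function, which is concave, this gives
\[
  1\le(w+2dh+1)\,t\,2^{-\Delta}+2^{-\Delta}+\mathrm H(0.02)<0.2,
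\]
a contradiction. Finally, $h=\Theta(\log n)$ and
$\Delta=O(\log((s/n)w\log n))$.
\end{proof}

\section{Summary, Discussion, and Conclusions}\label{sec:summary}

The extra logarithmic factor per dimension in range trees can be removed
only by a structure that is not box-local, and any structure that removes
it contains a locally decodable code better than those known.

Theorem~\ref{thm:box} also measures the price of distribution-sensitive
optimality. For $d\ge3$ and polylogarithmic word size, a box-local
structure can match the best comparison tree only if
\[
  s\ge n\cdot2^{\Omega(\log^{(d-2)/(d-1)}n)} .
\]
On a RAM, an overhead of this form gives range trees $O(\log n)$ worst-case
time, and an odds-on tree \cite{odds} then makes the expected time optimal.

The main task left is to remove the hypotheses about codes. Some smaller
questions may be more approachable.

\begin{op}
Does Theorem~\ref{thm:const}(b) hold for structures that are not oblivious?
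\end{op}

The obstacle is the factor $B$ in Lemma~\ref{lem:main}, which is lost
because the decoder does not know how popular a cell is.

\begin{op}
Can Theorem~\ref{thm:near}(b) be strengthened so that every $\alpha<d-1$,
and not just $\alpha<(d-1)/2$, improves on the known codes of constant
tolerance?
\end{op}

\begin{op}
Is there a similar reduction for testing whether a query point is maximal?
\end{op}

Our masking argument uses parity. For emptiness queries, a structure can
treat the rare nonempty answers differently from the rest.

\begin{op}
Does a converse hold? Would constant-probe LDCs of near-linear length give
faster range counting?
\end{op}

\end{document}
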